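\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Invariable generation of uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is invariably generated if no proper subgroup meets all of its conjugacy classes. We show that a uniform lattice in a non-split simple Lie group of higher rank is not invariably generated, except possibly in $SO(p,q)$ with $p,q\ge3$, or in $SO(n,2)$ with $n$ odd when the lattice contains a reflection. We reach the same conclusion for all anisotropic arithmetic groups, of every Lie type, over a number field which has a complex place and no proper subfield other than $\Q$.
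\end{abstract}

\maketitle

\section{Introduction}

Kantor, Lubotzky and Shalev \cite{KLS} asked which linear groups, and especially which arithmetic groups, are invariably generated. This paper deals with the cocompact case of their question.

A subset $S$ of a group $\Gamma$ \emph{invariably generates} $\Gamma$ if it still generates after each of its elements is replaced by an arbitrary conjugate. The group is IG if it has such a subset, and FIG if it has a finite one. Thus $\Gamma$ fails to be IG exactly when a proper subgroup meets every conjugacy class. Equivalently, $\Gamma$ has a nontrivial transitive action in which each element fixes a point.

By the main theorem of \cite{KLS}, a linear FIG group is virtually solvable. The proof uses finite quotients, which cannot detect the failure of IG. Wiegold \cite{W} showed that nonabelian free groups are not IG. Gelander \cite{Ge} extended this to non-elementary convergence groups, which include the lattices of rank one. Gelander and Meiri \cite{GM} then found arithmetic lattices in certain products which have the congruence subgroup property and are not IG.

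We know of no published result deciding the question for a lattice in a simple Lie group of higher rank. Such lattices have property (T) and no non-elementary actions on hyperbolic spaces \cite{Ha}. Our main result concerns these groups. For odd $n$, a \emph{reflection} in $SO(n,2)$ will mean an involution whose $(-1)$-eigenspace is a hyperplane.

\begin{theorem}\label{main}
Let $G$ be a connected simple Lie group with trivial center and real rank at least two. Assume that $G$ is not split over $\R$, and is not locally isomorphic to $SO(p,q)$ with $p,q\ge3$. Let $\Gamma$ be a uniform lattice in $G$. If $G=SO(n,2)^\circ$ with $n$ odd, assume that $\Gamma$ contains no reflection.

Then $\Gamma$ is not IG. More precisely, its nontrivial conjugacy classes have representatives $h_1,h_2,\dots$ which generate a subgroup of infinite index, isomorphic to the free product $\langle h_1\rangle*\langle h_2\rangle*\cdots$.
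\end{theorem}

Together with \cite{Ge}, this covers every uniform lattice in a complex simple Lie group, and in a noncompact non-split real group of exceptional type.

The proof does not require $\Gamma$ to be discrete. It therefore applies to lattices in products as well, and the other factors may then be split or $p$-adic.

\begin{theorem}\label{arith}
Let $k$ be a number field and $T$ a possibly infinite set of places which includes the archimedean ones. Let $\bG$ be a connected, absolutely almost simple, anisotropic $k$-group. Suppose that $k$ has a complex place $v$, use it to embed $k$ in $\C$, and put $k_0=k\cap\R$. Assume that every place of $k_0$ lies below a place $w$ of $k$ such that
\begin{equation}\label{bounding}
w=v,\quad\text{or}\quad w\notin T,\quad\text{or}\quad \bG(k_w)\text{ is compact}.
\end{equation}
Then no subgroup of $\bG(k)$ commensurable with $\bG(O_T)$ is IG.
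\end{theorem}

Here $O_T$ is the ring of $T$-integers, and $O$ will denote the ring of integers. If $k_0=\Q$ and $O_T=O$, then the assumption on places is automatic. This gives the following.

\begin{corollary}\label{generic}
Let $k$ be a number field which is not totally real and has no proper subfield other than $\Q$. Then $\bG(O)$ is not IG for any connected, absolutely almost simple, anisotropic $k$-group $\bG$.
\end{corollary}

The condition on subfields holds if $[k:\Q]$ is prime, and also in the typical case where the Galois group of the normal closure is the full symmetric group. For products of the following shape, no condition on the field is needed.

\begin{corollary}\label{product}
Let $G_1$ be a noncompact absolutely simple real Lie group and $G_2$ a complex simple Lie group, both connected with trivial center. Then no uniform lattice in $G_1\times G_2$ is IG.
\end{corollary}

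When $\Gamma$ is finitely generated, the subgroup we construct lies in a maximal subgroup. So these groups have infinite primitive actions without fixed-point-free elements.

The plan of conjugating class representatives into ping-pong position is that of \cite{Ge}. The idea of working in a single factor, where number theory rules out elliptic elements of infinite order, comes from \cite{GM}. The projective ping-pong goes back to Tits \cite{Ti} and Margulis--Soifer \cite{MS}.

The difficulty in higher rank is that every element has to take part, including the singular ones, and we may not pass to powers. Our contribution is to find one flag manifold on which this is possible. The relevance of short roots, and the special role of reflections, are familiar from the theory of identities with constants \cite{To,Go}.

Our results fall short of a classification. We do not treat non-uniform lattices, and we do not decide the cases excluded from Theorem~\ref{main}. The subgroups we construct do not act minimally on the flag manifold, and the next result shows that in the split case no such subgroup can work. It adapts an argument of Dey and Hurtado \cite{DH} for $SL_3(\R)$.

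\begin{proposition}\label{split}
Let $\Gamma$ be a lattice in a connected split simple Lie group $G$ with trivial center and rank at least two. Then every subgroup meeting all conjugacy classes of $\Gamma$ acts minimally on the full flag manifold of $G$.
\end{proposition}

The paper is arranged as follows. Section 2 introduces the flag manifold, and Section 3 studies the action of a semisimple element on it. The ping-pong argument is in Section 4. The results stated above are deduced in Section 5, and Section 6 lists some remaining questions.

\section{Preliminary results}

We use two elementary facts. Quotients of IG groups are IG. A subgroup meeting all conjugacy classes maps onto every finite quotient, by Jordan's theorem, so it has infinite index if it is proper.

Call $G$ \emph{admissible} if it is a connected complex simple group with trivial center, or one of the real groups allowed in Theorem~\ref{main}. Until the end of Section 4, $G$ is admissible. We write $G=\bG(\C)$ or $G=\bG(\R)^\circ$, with $\bG$ adjoint and absolutely simple. Zariski density refers to the complex algebraic group $\bG$. An element of $G$ is \emph{elliptic} if it lies in a compact subgroup.

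Let $\fa$ be a maximal $\R$-diagonalizable abelian subalgebra of $\fg=\operatorname{Lie}G$. Let $\Sigma$ be the restricted root system, with real root spaces $\fg_\alpha$. Order the roots of $\bG$ compatibly with $\Sigma$. Let $\theta$ be the highest root of $\bG$ and $\beta$ the highest short root, so that $\beta=\theta$ if there is only one root length. In types $A_n$ $(n\ge3)$, $E_6$, $E_7$ and $E_8$, the roots orthogonal to $\theta$ form an irreducible system, whose highest root we call $\theta'$.

The following table lists the admissible groups up to local isomorphism. It assigns to each of them a dominant weight $\mu$ of $\bG$ and a dominant root $\lambda\in\Sigma$.

\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l|c|c|c|c}
 & $G$ & $\mu$ & $\Sigma$ & $\lambda$ & multiplicity\\ \hline
1 & complex & $\beta$ & as for $\bG$ & highest short & $2$\\
2 & $SU(p,q),\ SO^*(2n)$ & $\theta$ & $C_r$ or $BC_r$ & highest & $2,\ 4$\\
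3 & $SO(n,2),\ n\ge5$ & $\theta$ & $C_2$ & highest & $n-2$\\
4 & $E_{6(-14)},\ E_{7(-25)}$ & $\theta$ & $BC_2,\ C_3$ & highest & $6,\ 8$\\
5 & $Sp(p,q)$ & $\beta$ & $C_r$ or $BC_r$ & highest & $4$\\
6 & $SL_n(\mathbb H),\ E_{6(-26)}$ & $\theta+\theta'$ & $A_{n-1},\ A_2$ & highest & $4,\ 8$\\
7 & $E_{6(2)},\ E_{7(-5)},\ E_{8(-24)}$ & $\theta+\theta'$ & $F_4$ & highest short & $2,\ 4,\ 8$
\end{tabular}
\end{center}

The last column gives $\dim_\R\fg_\alpha$ for all roots in rows 1 and 6, and for the short roots in row 7. In rows 2--5 it refers to the roots $\varepsilon_i-\varepsilon_j$, in the usual coordinates in which $\lambda=2\varepsilon_1$. In Bourbaki's numbering, $\theta+\theta'$ is $\omega_2+\omega_{2n-2}$, $\omega_1+\omega_6$, $\omega_6$ and $\omega_1$ in types $A_{2n-1}$, $E_6$, $E_7$ and $E_8$ respectively.

From the Satake diagrams \cite[Ch.~X]{He} one reads off these data, and also two further facts. First, $\mu|_\fa$ is a positive multiple of $\lambda$. Second, $\mu$ is orthogonal to every root of $\bG$ which vanishes on $\fa$.

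Let $V$ be the irreducible complex $\bG$-module of highest weight $\mu$. Since $-\mu$ is conjugate to $\mu$ under the Weyl group, $V$ has a nondegenerate invariant bilinear form $\pair{\ }{\ }$, and $|\pair xy|=|\pair yx|$. By the second fact, the $\fa$-weight spaces of weights $\pm\mu|_\fa$ are lines $y_\pm=\C v_\pm$. We normalize so that $\pair{v_-}{v_+}=1$. Put
$$
X=\bG(\C)y_+\subset\PP(V),\qquad F=Gy_+\subset X .
$$
The manifold $F$ is compact, because a minimal parabolic subgroup of $G$ fixes $y_+$. Every nonempty open subset of $G$ is Zariski dense in $\bG$. Hence every nonempty open subset of $F$ is Zariski dense in the irreducible variety $X$, and in particular spans $V$.

We use the same letter for a point of $\PP(V)$ and a vector representing it. Fix a Hermitian norm on $V$ and set
$$
\delta(x,y)=\frac{|\pair xy|}{\|x\|\,\|y\|}.
$$
Two points of $X$ are \emph{opposite} if $\delta(x,y)>0$. Two subsets are opposite if each point of one is opposite to each point of the other. Since $\pair{v_+}{v_+}=0$, opposite subsets are disjoint.

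\begin{lemma}\label{xzero}
We have $y_-\in F$. Moreover, there is $x_0\in F$ with the following property. For every $Y\ne0$ in the closed positive chamber of $\fa$, the components of $x_0$ in the highest and lowest eigenspaces of $Y$ on $V$ are nonzero multiples of $v_+$ and $v_-$.
\end{lemma}

\begin{proof}
Take $0\neq Z\in\fg_{-\lambda}$. It belongs to an $\mathfrak{sl}_2$-triple whose other members lie in $\fa$ and $\fg_\lambda$. For this triple $v_+$ is a highest weight vector, of weight $d>0$, where $\mu|_\fa=\frac d2\lambda$. Put
$$
x_0=\exp(Z)v_+=\sum_{j=0}^d Z^jv_+/j! .
$$
The $j$th term is nonzero and has $\fa$-weight $(\frac d2-j)\lambda$. The last term therefore spans $y_-$, and $y_-=\lim_{t\to\infty}\exp(tZ)y_+$ lies in $F$.

A dominant root of an irreducible system involves every simple root with positive coefficient. So $\lambda(Y)>0$, and the second assertion follows.
\end{proof}

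\section{Semisimple elements}

We call an element $g\ne1$ of $G$ \emph{separated} if there are a nonempty open set $U\subset F$ and a constant $c>0$ such that
$$
\delta(y,g^nx)\ge c\qquad\text{for all }x,y\in U\text{ and all }n\in\Z\text{ with }g^n\ne1 .
$$
This property is invariant under conjugation in $G$. In this section we prove the following.

\begin{proposition}\label{separated}
Let $1\ne g\in G$ be semisimple, and either of finite order or not elliptic. If $G=SO(n,2)^\circ$ with $n$ odd, assume that no power of $g$ is a reflection. Then $g$ is separated.
\end{proposition}

The first lemma handles any finite number of powers of $g$.

\begin{lemma}\label{onepower}
Let $1\ne h\in G$ be semisimple. If $G=SO(n,2)^\circ$ with $n$ odd, assume that $h$ is not a reflection. Then $\pair{x}{hx}\ne0$ for some $x\in X$.
\end{lemma}

\begin{proof}
In this proof, roots are taken with respect to a maximal torus of $\bG$ containing $h$.

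\smallskip
{\bf Claim.} There are pairwise orthogonal roots $\alpha_1,\dots,\alpha_s$, with $s=1$ in rows 1--5 and $s=2$ in rows 6--7, such that $\alpha_i(h)\ne1$ for all $i$ and $\sum\alpha_i$ is conjugate to $\mu$.
\smallskip

The short roots generate the root lattice, and $\bG$ is adjoint. So some short root is nontrivial on $h$. This proves the claim whenever $\mu=\beta$. The only other case in rows 1--5 is $SO(n,2)$ with $n$ odd. There the long roots are $\pm e_i\pm e_j$, and the only nontrivial element of the torus killed by all of them is a reflection.

In rows 6--7 the Weyl group is transitive on pairs of orthogonal roots, since the roots orthogonal to $\theta$ form an irreducible simply laced system. So it suffices to find two orthogonal roots which are nontrivial on $h$.

For $SL_n(\mathbb H)$, lift $h$ to a nonscalar element of $SL_n(\mathbb H)\subset SL_{2n}(\C)$. Its real eigenvalues have even multiplicity, and its other eigenvalues have multiplicity at most $n$. Thus all multiplicities are at most $2n-2$. Hence there are two disjoint pairs of indices, each carrying unequal eigenvalues, and these give the two roots.

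In type $E$, choose a root $\alpha$ with $\alpha(h)\ne1$. We may assume that all roots orthogonal to $\alpha$ are trivial on $h$. Regard $\alpha$ as the highest root. Then only one simple root is not orthogonal to $\alpha$, and the roots $\gamma$ with $(\gamma,\alpha^\vee)=1$ are those involving that simple root with coefficient one. They therefore all take the same value $t$ on $h$. Since $\alpha$ is a sum of two of them, $t\ne1$. Two of them are orthogonal, as one sees in a subsystem of type $D_4$ containing $\alpha$. This proves the claim.

Let $u\in V$ be a nonzero vector of the extremal weight $\sum\alpha_i$, and let $f_i$ be a root vector for $-\alpha_i$. The corresponding copies of $\mathfrak{sl}_2$ commute, and $u$ is a highest weight vector of weight $2$ for each of them. So $u'=f_1^2\cdots f_s^2u$ is a nonzero vector of weight $-\sum\alpha_i$, and $\pair u{u'}\ne0$.

Put $t_i=\alpha_i(h)$ and $x=\exp(\sum f_i)u\in X$. Then $hx=(\prod t_i)\exp(\sum t_i^{-1}f_i)u$, and so
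$$
\pair x{hx}=\Big(\prod t_i\Big)\Big\langle u,\ \exp\Big(\sum(t_i^{-1}-1)f_i\Big)u\Big\rangle
=\pair u{u'}\prod_{i=1}^s\frac{(t_i-1)^2}{2t_i}\ne0 . \qedhere
$$
\end{proof}

Now let $g$ be semisimple and not elliptic. After conjugating, its Jordan decomposition is $g=ae=ea$, where $e$ is elliptic and $a=\exp Y$, with $Y\ne0$ in the closed positive chamber of $\fa$. Let $L$ be the centralizer of $a$ in $G$. Let $M$ be the closure of $\langle e\rangle$, a compact abelian subgroup of $L$. The next lemma will control the large powers of $g$.

\begin{lemma}\label{bigcell}
There is $l\in L$ such that $\pair{lv_-}{mlv_+}\ne0$ for all $m\in M$.
\end{lemma}

\begin{proof}
Let $F_+=Ly_+$, a flag manifold of $L$. Let $\Sigma_L$ be the set of restricted roots vanishing on $Y$. It is the subsystem spanned by a proper subset of the simple roots. Call an irreducible component of $\Sigma_L$ \emph{active} if it is not orthogonal to $\lambda$.

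In rows 2--5 we have $\varepsilon_1(Y)>0$, so an active component consists of roots $\varepsilon_i-\varepsilon_j$. In row 7 an active component contains the short end node of the diagram $F_4$. So it either consists of short roots or is the subsystem $C_3$. By the table, one of the following three cases occurs.

\smallskip
\emph{Case 1: all roots in active components have even multiplicity.}
It suffices to show that $e$ fixes a point $ly_+$ of $F_+$, since $mlv_+$ is then a nonzero multiple of $lv_+$ for every $m\in M$.

Consider the Bruhat decomposition of $F_+$. For $w$ in the Weyl group of $\Sigma_L$, the cell through $wy_+$ is parametrized by $Z\mapsto\exp(Z)wy_+$. Here $Z$ runs over the sum of the spaces $\fg_\alpha$ with $\alpha\in\Sigma_L$ positive and $(\alpha,w\lambda)<0$. These roots lie in active components. Hence all cells have even dimension, and they form a basis of $H_*(F_+,\Q)$.

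We check that $L$ acts trivially on this homology. If $G$ is complex, then $L$ is connected. Otherwise $L\subset L^\circ\mathbf S(\R)$, where $\mathbf S$ is the maximal split torus with Lie algebra $\fa$; see \cite[\S14]{BT}. The group $\mathbf S(\R)$ preserves each cell, and acts by a real scalar on each of the even-dimensional spaces $\fg_\alpha$ involved. So it preserves the orientation of every cell, as required.

The Lefschetz number of $e$ on $F_+$ is therefore the number of cells. Thus $e$ has a fixed point.

\smallskip
\emph{Case 2: $G=SO(n,2)^\circ$ with $n\ge5$, and $\Sigma_L=\{\pm(\varepsilon_1-\varepsilon_2)\}$.}
Here $F_+$ is a sphere of dimension $n-2$, on which $L$ is $2$-transitive. The orbit of $y_+$ under the negative root group is the complement of a single point $z$. This root group fixes $v_-$, so every point of $F_+\setminus\{z\}$ is opposite to $y_-$.

An orbit of $M$ is a finite disjoint union of tori, so $M$ is not transitive on $F_+$. By $2$-transitivity we can choose $l\in L$ such that $ly_+$ and $lz$ lie in different $M$-orbits. Then $Mly_+$ is opposite to $ly_-$.

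\smallskip
\emph{Case 3: $G$ is in row 7 and $\Sigma_L$ has type $C_3$.}
Now $Y$ is proportional to $\theta^\vee$. The derived algebra $\fl'$ of $\operatorname{Lie}L$ is the Hermitian algebra $\mathfrak{su}(3,3)$, $\mathfrak{so}^*(12)$ or $\mathfrak e_{7(-25)}$ respectively, and $\operatorname{Lie}L=\R Y\oplus\fl'$. The weight $\mu=\theta+\theta'$ restricts to the highest root $\theta'$ of $\fl'$. So the highest and lowest eigenspaces of $Y$ on $V$ are both isomorphic to the adjoint module $\fl'_\C$, up to characters of $L$. The pairing between them is a nonzero multiple of the Killing form $\kappa$.

Let $\mathcal N$ be the set of lines in $\fl'$ spanned by real elements of the minimal nilpotent orbit of $\fl'_\C$. The lines $y_\pm$ correspond to the root spaces of $\pm\theta'$, which are real. The members of $\mathcal N$ correspond to the real parabolic subgroups of one type. Two members pair nontrivially under $\kappa$ exactly when these subgroups are opposite, and $L$ is transitive on such pairs. It therefore suffices to find $w,w'\in\mathcal N$ with
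\begin{equation}\label{kappa}
\kappa(w',\Ad(m)w)\ne0\qquad\text{for all }m\in M .
\end{equation}

Let $K$ be a maximal compact subgroup of $L$ containing $e$. An automorphism of a compact semisimple Lie algebra fixes a regular element. So $\Ad(e)$ fixes a regular element of $\operatorname{Lie}K$. The centralizer of this element in $K^\circ$ is a maximal torus $D$ normalized by $e$. Since $\fl'$ is Hermitian, $\operatorname{Lie}D$ is a Cartan subalgebra of $\fl'$. From $L\subset L^\circ\mathbf S(\R)$ we get $e^2\in K\cap L^\circ=K^\circ$. Hence $e^2\in D$, and $M\subset D\cup eD$.

Each noncompact root $\gamma$ of $\fl'$ with respect to $D$ determines a subalgebra $\mathfrak s_\gamma=\mathfrak s_{-\gamma}\cong\mathfrak{sl}_2(\R)$. A nonzero nilpotent element of $\mathfrak s_\gamma$ spans a line in $\mathcal N$. Its component in $\operatorname{Lie}D$ is a nonzero multiple of $i\gamma^\vee$, since otherwise the element would be semisimple. Consequently, if $\gamma'\ne\pm\gamma$ and $(\gamma,\gamma')\ne0$, then any nonzero nilpotent elements of $\mathfrak s_\gamma$ and $\mathfrak s_{\gamma'}$ pair nontrivially.

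Fix a noncompact root $\gamma$ and a nonzero nilpotent $w\in\mathfrak s_\gamma$. Then $\Ad(M)w\subset\mathfrak s_\gamma\cup\mathfrak s_{e\gamma}$. To obtain \eqref{kappa}, we need a noncompact root $\gamma'$ which is neither proportional nor orthogonal to either of $\gamma$ and $e\gamma$.

Form a graph on the noncompact roots modulo sign, joining distinct vertices when they are not orthogonal. We need any two vertices, possibly equal, to have a common neighbor. For $\mathfrak{su}(3,3)$ the vertices are the cells of a $3\times3$ array, joined if they share a row or a column, and the assertion is clear. For $\mathfrak{so}^*(12)$ the graph is regular of degree $8$ on $15$ vertices. For $\mathfrak e_{7(-25)}$ it is regular of degree $16$ on $27$ vertices. In these two cases the degree exceeds half the number of vertices, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{separated}]
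By Lemma~\ref{onepower}, if $g^n\ne1$ then the condition $\pair x{g^nx}\ne0$ defines a nonempty Zariski open subset of $X$. Any finite number of these conditions can be met at a point of any given nonempty open subset of $F$. The required inequality then holds near that point, for those values of $n$. This settles the case of finite order. In the remaining case it suffices to find an open set on which the inequality holds for all large $|n|$.

Write $g=ae$ as above. Let $\rho=\exp\mu(Y)>1$, so that the eigenvalues of $a$ on $V$ lie in $[\rho^{-1},\rho]$. Let $\pi_\pm$ be the spectral projections of $a$ for the eigenvalues $\rho^{\pm1}$. They commute with $L$, and the image of $\pi_+$ is orthogonal to every eigenspace of $a$ except the image of $\pi_-$.

Put $x_1=lx_0$, with $x_0$ from Lemma~\ref{xzero} and $l$ from Lemma~\ref{bigcell}. For $m\in M$, the number
$$
\pair{x_1}{m\pi_+x_1}=\pair{l\pi_-x_0}{ml\pi_+x_0}
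$$
is a nonzero multiple of $\pair{lv_-}{mlv_+}$, so it is nonzero. Since $M$ is compact, there are a neighborhood $U$ of $x_1$ and $c_0>0$ such that $|\pair y{m\pi_+x}|\ge2c_0$ for all $m\in M$ and all unit vectors $x,y$ representing points of $U$.

As $n\to+\infty$ we have $\rho^{-n}g^n-e^n\pi_+\to0$. So for all large $n$ and all such $x,y$,
$$
|\pair y{g^nx}|\ge c_0\rho^n
\qquad\text{and}\qquad
|\pair y{g^{-n}x}|=|\pair x{g^ny}|\ge c_0\rho^n .
$$
Finally $\|g^{\pm n}\|=O(\rho^n)$. Hence $\delta(y,g^{\pm n}x)$ is bounded below by a positive constant, as required.
\end{proof}

\section{Subgroups meeting every conjugacy class}

We can now prove the general criterion behind our results.

\begin{theorem}\label{criterion}
Let $G$ be admissible and let $\Gamma\le G$ be a countable subgroup, not necessarily discrete. Assume the following.
\begin{itemize}
\item[(i)] $\Gamma$ is Zariski dense, and $G=\Gamma\Omega$ for some compact set $\Omega$.
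\item[(ii)] Every element of $\Gamma$ is semisimple, and every elliptic element of $\Gamma$ has finite order.
\item[(iii)] If $G=SO(n,2)^\circ$ with $n$ odd, then $\Gamma$ contains no reflection.
\end{itemize}
Then the nontrivial conjugacy classes of $\Gamma$ have representatives $h_i$ which generate a discrete proper subgroup of $\Gamma$, and this subgroup is the free product of the groups $\langle h_i\rangle$. In particular $\Gamma$ is not IG.
\end{theorem}

Call $(y,x)\in F\times F$ a \emph{limit pair} if scalar multiples of some sequence $\gamma_j\in\Gamma$ converge to the operator $z\mapsto\pair xz\,y$. In that case $\gamma_jz\to y$, uniformly for $z$ in any compact set opposite to $x$. Taking adjoints with respect to the invariant form, we also see that $\gamma_j^{-1}z\to x$, uniformly for $z$ in any compact set opposite to $y$.

\begin{lemma}\label{pairs}
Assume {\rm(i)}. For every $y\in F$ and every nonempty open $U\subset F$ there is a limit pair $(y,x)$ with $x\in U$.
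\end{lemma}

\begin{proof}
Let $a_0$ be the exponential of a point of the open positive chamber. Suitable multiples of $a_0^j$ converge to $z\mapsto\pair{v_-}z\,v_+$. Write $y=by_+$ with $b\in G$, and write $ba_0^j=\gamma_j\omega_j$ with $\gamma_j\in\Gamma$ and $\omega_j\in\Omega$. Passing to a subsequence, assume $\omega_j\to\omega$. Then $(\gamma_j)$ exhibits the limit pair $(y,x')$, where $x'=\omega y_-$.

In the same way, a point $u\in U$ belongs to a limit pair $(u,u')$, exhibited by a sequence $(\eta_j)$. Since $\Gamma$ is irreducible on $V$, there is $\gamma\in\Gamma$ with $\gamma x'$ opposite to $u'$. Then $\eta_j\gamma x'\to u$, so $\eta x'\in U$ for some $\eta\in\Gamma$. The sequence $(\gamma_j\eta^{-1})$ exhibits the limit pair $(y,\eta x')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Every nonempty open subset of $F$ spans $V$, so it contains two opposite points. Starting from $D_{-1}=F$, we can therefore choose compact sets $B_i,D_i\subset D_{i-1}$ for $i\ge0$, with nonempty interiors, such that $B_i$ is opposite to $D_i$. For $i\ge1$ put
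$$
Z_i=B_0\cup\dots\cup B_{i-1}\cup D_i .
$$
This set is compact, is opposite to $B_i$, and contains $B_j$ for every $j\ne i$.

Let $g_1,g_2,\dots$ represent the nontrivial conjugacy classes of $\Gamma$, and fix $i$. By Proposition~\ref{separated}, $g_i$ is separated. Let $U$ and $c$ be as in the definition. By Lemma~\ref{pairs} there is a limit pair $(y,x)$ with $y$ in the interior of $B_i$ and $x\in U$. The compact set
$$
C=\{z\in F:\delta(x,z)\ge c\}
$$
is opposite to $x$, and it contains $g_i^nU$ whenever $g_i^n\ne1$. So there is $\gamma\in\Gamma$ with $\gamma^{-1}Z_i\subset U$ and $\gamma C\subset B_i$. The conjugate $h_i=\gamma g_i\gamma^{-1}$ satisfies
$$
h_i^nB_j\subset B_i\qquad\text{whenever } j\ne i\text{ and }h_i^n\ne1 .
$$

It follows that every nonempty reduced word in the groups $\langle h_i\rangle$ maps $B_0$ into $D_0$, which is disjoint from $B_0$. Hence $H=\langle h_1,h_2,\dots\rangle$ is the free product of these groups, and is discrete.

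Finally, take a limit pair $(y,x)$ with $y$ in the interior of $B_0$, exhibited by $(\gamma_j)$, and a point $z\in B_0$ opposite to $x$. For large $j$ we have $\gamma_j\ne1$ and $\gamma_jz\in B_0$. Thus $\gamma_j\notin H$, and $H\ne\Gamma$.
\end{proof}

\section{Lattices and arithmetic groups}

The standard results on lattices used below can be found in \cite{Ma,PR}.

\begin{proof}[Proof of Theorem~\ref{main}]
A uniform lattice is Zariski dense, by Borel's density theorem, and consists of semisimple elements. Its elliptic elements have finite order because it is discrete. So Theorem~\ref{criterion} applies. The resulting subgroup has infinite index by the remark at the start of Section 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arith}]
Let $\Gamma\le\bG(k)$ be commensurable with $\bG(O_T)$, and let $G$ be the adjoint group of $\bG(k_v)=\bG(\C)$. It suffices to check the hypotheses of Theorem~\ref{criterion} for the quotient $\Ad\Gamma\le G$.

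Since $\bG$ is anisotropic, $\bG(k)$ consists of semisimple elements, and $\Gamma\cap\bG(O)$ is cocompact in $\bG(k\otimes_\Q\R)$. This subgroup is Zariski dense, because $\bG(k_v)$ is not compact. Projecting to $G$, we obtain (i) and the first half of (ii).

Suppose that $g\in\Gamma$ and that $\Ad g$ is elliptic in $G$. Let $f\in k[t]$ be the characteristic polynomial of $\Ad g$ on the Lie algebra of $\bG$. Its complex roots lie on the unit circle. They are permuted by inversion, with multiplicities, since $\Ad g$ preserves the Killing form. So they are permuted by complex conjugation, and $f\in k_0[t]$.

Let $u$ be any place of $k_0$, and choose $w$ above $u$ as in \eqref{bounding}. In each of the three cases, the group generated by $\Ad g$ is bounded over $k_w$. Hence all roots of $f$ in an algebraic closure of $(k_0)_u$ have absolute value one. This holds for every $u$, so the roots of $f$ are roots of unity by Kronecker's theorem. As $\Ad g$ is semisimple, it has finite order.
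\end{proof}

\begin{proof}[Proof of Corollary~\ref{product}]
We show that the projection $\Gamma_2$ of the lattice to $G_2$ satisfies the hypotheses of Theorem~\ref{criterion}. If the lattice is reducible, then $\Gamma_2$ is a uniform lattice and this is clear.

Otherwise, Margulis' arithmeticity theorem shows that $\Gamma_2$ is commensurable with $\bG(O)$, for an anisotropic adjoint absolutely simple group $\bG$ over a number field $k$. The field $k$ has exactly one complex place $v$, with $\bG(k_v)=G_2$, and $\bG$ is noncompact at exactly one real place.

Let $T$ consist of the archimedean places. An archimedean place of $k_0$ which is not below $v$ lies below $[k:k_0]\ge2$ real places of $k$, and $\bG$ is compact at one of them at least. So the assumption of Theorem~\ref{arith} holds. Its proof gives (i) and (ii) for $\bG(O)$, and these conditions pass to commensurable subgroups of $G_2$.
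\end{proof}

\begin{proof}[Proof of Proposition~\ref{split}]
By arithmeticity, $\Gamma\le\bG(k)$ is commensurable with $\bG(O)$, where $\bG$ is adjoint and $G=\bG(k_v)^\circ$ for a real place $v$. Let $H\le\Gamma$ meet all conjugacy classes. Then $H$ and $\Gamma$ have the same reduction modulo almost every prime, so $H$ is Zariski dense. By \cite[\S3.6]{Be}, $H$ has a unique minimal nonempty closed invariant subset $\Lambda$ in the full flag manifold $G/B$, and $\Lambda$ is Zariski dense.

Fix a simple root $\alpha$, with corresponding parabolic subgroup $P_\alpha\supset B$ of semisimple rank one. Call the fibers of $G/B\to G/P_\alpha$ the $\alpha$-circles. Consider the maximal real torus which is the product of the connected center of a Levi subgroup of $P_\alpha$ and a circle in its derived group. By \cite[\S3]{PrR}, any prescribed maximal $k_v$-torus has a conjugate $\mathbf T$ which is defined over $k$ and whose Galois group contains the Weyl group. Take such a $\mathbf T$, and conjugate $B$ and $P_\alpha$ accordingly.

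The torus $\mathbf T$ has no nontrivial proper $k$-subtorus. In particular it is anisotropic, so $\Gamma\cap\mathbf T(k_v)^\circ$ is cocompact in $\mathbf T(k_v)$. This group therefore contains an element $\gamma$ whose hyperbolic part contracts the unipotent radical $N^-$ opposite to that of $P_\alpha$. Every nontrivial power of $\gamma$ generates a Zariski dense subgroup of $\mathbf T$. So no root takes a root of unity as its value on $\gamma$, and $\gamma$ acts on the circle $P_\alpha/B$ as an irrational rotation.

Replacing $H$ by a conjugate, we may assume that $\gamma\in H$. By Zariski density, $\Lambda$ meets $N^-P_\alpha/B$. The forward $\gamma$-orbit of a point of this intersection accumulates on all of $P_\alpha/B$. Thus $\Lambda$ contains an $\alpha$-circle.

The union of the $\alpha$-circles contained in $\Lambda$ is closed and $H$-invariant, so it equals $\Lambda$. This holds for every $\alpha$. Any two points of $G/B$ are joined by a chain of such circles, and hence $\Lambda=G/B$.
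\end{proof}

\section{Open problems}

The following cases are not reached by our method.
\medskip

1. Can a uniform lattice in a split simple Lie group of higher rank, such as $SL_3(\R)$, be IG?
\medskip

2. Can a uniform lattice in $SO(p,q)$ with $p\ge q+2$ and $q\ge3$ be IG? Is the assumption on reflections in Theorem~\ref{main} necessary?
\medskip

3. Can an irreducible uniform lattice in $SL_2(\R)\times SL_2(\R)$ be IG? Such a lattice has elements of infinite order which are elliptic in either prescribed factor. The question is therefore tied to the problem of finding discrete subgroups of products which have dense projections and are not lattices; see \cite{BFML}.
\medskip

{\bf Remark.} Problem 10 of \cite{KLS} asks whether the profinite completion of a non-elementary hyperbolic group always fails to be FIG. Two known results combine to give a negative answer. There is a hyperbolic group which is not residually finite \cite{OAI}. By \cite{KW}, there is then a nontrivial hyperbolic group $A$ with no proper subgroup of finite index. The non-elementary hyperbolic group $A*\Z$ has profinite completion $\widehat\Z$, which is FIG.

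\end{document}
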